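\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\allowdisplaybreaks
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Blowup for the 3D MHD system with only magnetic diffusion]{Finite-time blowup of small solutions to the 3D incompressible MHD system with only magnetic diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A background magnetic field is known to stabilize the 3D incompressible resistive magnetohydrodynamic (MHD) system in $\R^3$ even when the viscosity acts in a single direction. We show that this fails in the strongest sense when the viscosity is absent, although the magnetic diffusion is full and the linearized system is damped. For every $m$, there are Schwartz perturbations of a constant magnetic field, arbitrarily small in $H^m(\R^3)$, whose solutions blow up in finite time. There is no external force. The singularity is produced by a cascade of short waves, which starts from a helical instability of a weak and slender vortex aligned with the field.
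\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the 3D incompressible magnetohydrodynamic (MHD) system with magnetic diffusion and no viscosity,
\begin{equation}\label{mhd0}
\begin{cases}
\p_t u+u\cdot\na u+\na P=B\cdot\na B,\qquad x\in\R^3,\ t>0,\\
\p_t B+u\cdot\na B-\Delta B=B\cdot\na u,\\
\na\cdot u=\na\cdot B=0 .
\end{cases}
\end{equation}
Here $u$ is the velocity, $P$ the total pressure and $B$ the magnetic field. This is a natural model for liquid metals, whose viscosity is several orders of magnitude smaller than their magnetic diffusivity \cite{Davi}.

We ask whether small perturbations of the steady state $(u,B)=(0,e_3)$ remain smooth. With $b=B-e_3$, they obey
\begin{equation}\label{mhd}
\begin{cases}
\p_t u+u\cdot\na u+\na P=b\cdot\na b+\p_3b,\\
\p_t b+u\cdot\na b-\Delta b=b\cdot\na u+\p_3u,\\
\na\cdot u=\na\cdot b=0,\qquad (u,b)|_{t=0}=(u_0,b_0).
\end{cases}
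\end{equation}
There are reasons to expect that they do. The linearization of \eqref{mhd} leads to the wave equation
$$\p_t^2u-\Delta\p_tu-\p_3^2u=0 .$$
Every Fourier mode with $\xi_3\ne0$ decays, and at high frequencies the velocity decays at the rate $\xi_3^2/|\xi|^2$. This Joule damping is the stabilizing effect seen in experiments. Lin, Wu and Zhu \cite{LWZ} showed how much it can accomplish. For the system with viscosity $\p_1^2u$, magnetic diffusion $(\p_1^2+\p_2^2)b$ and background field $e_2$, they proved that all small $H^4(\R^3)$ perturbations are global and stay small. The natural next question is whether full magnetic diffusion can replace this last viscous term. To our knowledge, the small data global well-posedness of \eqref{mhd} in $\R^3$ has remained open. We answer it in the negative.

\begin{theorem}\label{main}
Let $m\ge3$ be an integer and let $\epsilon_0>0$. There are divergence-free Schwartz fields $u_0,b_0$ with
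$$\|u_0\|_{H^m(\R^3)}+\|b_0\|_{H^m(\R^3)}\le\epsilon_0$$
and a time $T_*<\infty$ such that the solution of \eqref{mhd} belongs to $C([0,T_*);H^\infty)$ and
$$\sup_{t<T_*}\|(u,b)(t)\|_{L^\infty}\le\epsilon_0,\qquad \limsup_{t\uparrow T_*}\|\na\times u(t)\|_{L^\infty}=\infty .$$
\end{theorem}

Three remarks are in order. First, by rotation and scaling the theorem holds for every nonzero background field and every positive magnetic diffusivity. Second, it does not follow from the blowup of the Euler equations. The reduction $B\equiv0$ is unavailable. Moreover, smallness is free for the Euler equations by scaling, whereas here a velocity gradient of size $\epsilon_0$ competes with a damping rate of order one. Third, our data are long in the direction of the field. The theorem says nothing about smallness in weighted spaces, about the 2D system, or about the Navier--Stokes equations with one-directional dissipation discussed in \cite{LWZ}.

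The stability of a background field has a large literature. It holds for localized perturbations in ideal MHD \cite{BSS}, for viscous systems without magnetic diffusion \cite{AZ,LZ}, and for several mixtures of partial viscosity and magnetic diffusion \cite{LWZZ,LWZ,LWZ2,WuZhu}. With magnetic diffusion alone, global small solutions are known on periodic domains. We mention \cite{WZ,ZhouZhu} in two dimensions, the theorem of Chen, Zhang and Zhou \cite{CZZ} for Diophantine background fields on $\mathbb T^3$, and the work of Jiu, Xie and Yan \cite{JXY} on symmetric perturbations of $e_3$.

\medskip
We now describe the proof. It superposes infinitely many short waves, each amplified by the shear of its predecessor. This strategy goes back to C\'ordoba and Mart\'inez-Zoroa \cite{CM}. The amplification mechanism is the one used for the unforced Euler equations by OpenAI \cite{OA} (see also \cite{Zheng}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. From \cite{ABC} we also take the frame and couplings below, the two-scale expansion, and the device of cancelling the residual of each approximate solution at the next step. No theorem of these papers is used.

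Let $N(t)$ be a trace-free $C^1$ matrix, thought of as the velocity gradient along a trajectory. A \emph{wave over $N$} is a pair of nonzero vectors $(k,a)$ with $k\cdot a=0$ and
\begin{equation}\label{wave}
\dot k=-N^Tk,\qquad \dot a=-Na+2\frac{k\cdot Na}{|k|^2}k-\gamma a,
\end{equation}
where $\gamma(t)\in[0,4]$ is continuous. These are the classical short-wave equations \cite{CC,LH}, and $\gamma$ will be the Joule damping $(B\cdot k)^2/|k|^2$. The wave adds the shear $a\otimes k$ to the velocity gradient. We put
\begin{gather*}
E_1=k/|k|,\qquad E_2=a/|a|,\qquad E_3=E_1\times E_2,\\
\sigma=|k||a|,\qquad \nu=E_1\cdot NE_2,\qquad \eta=E_3\cdot NE_2 .
\end{gather*}
When $\sigma$ is large and $\nu>0$, a further wave over $N+a\otimes k$ can grow by a factor of about $\exp(c\sqrt{\nu/|\eta|})$.

There are three new difficulties. The first is the mean flow driven by each new wave. It is only polynomially small in the frequency, and it lives in a violently unstable background. In \cite{OA,ABC} it is found from a two-point boundary value problem in time, which is coercive because of an upper bound on the pressure Hessian. Here the induction equation is irreversible and the Lorentz force is not a gradient. We therefore solve for the mean flow \emph{forward} in time. We confine the new wave to a thin sheet parallel to the wave fronts of its predecessor. The mean flow is then smooth along these fronts, and Lemma \ref{thin} shows that the shear of the predecessor does not amplify it exponentially.

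The older part of the flow still amplifies the mean flow, and the gain of the new wave must exceed this loss. This is the second difficulty. It forces $\eta$ to be extremely small, and we arrange for $\eta$ to \emph{cross zero} at every step. Let $Q$ be a large absolute constant and $S=h^Q$. A wave over $N$ on $[0,T]$ is \emph{$h$-tuned} if
\begin{itemize}
\item[(T1)] $1/h\le T\le h$ and $|N|,|\dot N|,|F_N|\le h$, where $\dot F_N=NF_N$ and $F_N(0)=I$;
\item[(T2)] $\sigma\le hS$, $\ \sigma(T)=S$, $\ \nu(T)\ge1/h$ and $\eta(T)=0$;
\item[(T3)] $|\dot\eta|\ge1/h$ on $[T-1/h,T]$, and $|\eta|\ge h^{-2}$ at each earlier time at which $\sigma\ge1$.
\end{itemize}
This property reproduces itself.

\begin{proposition}\label{ode}
There are absolute constants $Q,C_1,h_0$ with the following property. Let $h\ge h_0$, $S=h^Q$, $h_+=S^{C_1}$ and $S_+=h_+^Q$. Let $(k_0,a_0)$ be an $h$-tuned wave over $N$ on $[0,T]$, and let $M=N+a_0\otimes k_0$. Then there are times $T-S^{-1/11}<t_-<t_a<t_f<T$, vectors $k_*,a_*$, and a nondecreasing function $g:[0,t_f]\to[e^{-S},1]$ with
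$$|a_*|/2\le g(t_a)\le\exp(-S^{1/21}),$$
such that the following holds. Let $\wt M$ be trace-free and $C^1$ with $|\wt M-M|\le1/h_+$. Let $(\wt k,\wt a)$ be a wave over $\wt M$ on $[0,t_f]$ such that $\wt k(0)=k_*$ and $\wt a(t_-)$ is the orthogonal projection of $a_*$ on $\wt k(t_-)^\perp$.
\begin{itemize}
\item[(i)] We have $1/h_+\le|\wt k|\le h_+$, $\ |\wt k||\wt a|\le h_+$ and $|\wt a|\le\exp(S^{1/100})g$. For $s\le t$, the propagator of the amplitude equation from $s$ to $t$ has norm at most $\exp(S^{1/100})g(t)/g(s)$.
\item[(ii)] If also $|\frac{d}{dt}(\wt M-M)|\le1/h_+$, there are $T_+\in(t_a+1/S,t_f)$ and $0<c\le h_+S_+$ such that $(\wt k,c\wt a)$ is $h_+$-tuned over $\wt M$ on $[0,T_+]$.
\end{itemize}
\end{proposition}

The third difficulty is to start from small data. We use an axisymmetric vortex with an axial jet, of amplitude $\ve^4$ and length $\ve^{-6}$. Joule damping limits the growth rate of its axisymmetric perturbations to $C\ve^8$. Helical waves whose wave vector is almost orthogonal to the field escape the damping and grow at the rate $\ve^7$. This is a form of Pedley's instability of rotating shear flows \cite{Ped}. A helical wave with an axisymmetric envelope drives only an axisymmetric mean flow, so it can serve as the first wave.

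Section \ref{sec-ode} proves Proposition \ref{ode}. Section \ref{sec-lin} contains the estimates for the linearized system, and Section \ref{sec-add} shows how to add one wave to an approximate solution. Section \ref{sec-first} constructs the first wave, and Section \ref{sec-thm} proves Theorem \ref{main}. The letter $C$ denotes absolute constants unless stated otherwise.

\section{Proof of Proposition \ref{ode}}\label{sec-ode}

In this section $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le h^CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. We take $Q$ so large that each such factor $h^C$ is at most $S^{1/1000}$. The constant $C_1$ is chosen at the end, and then $h_0$.

\subsection*{Step 1. The equations in the moving frame}
For any wave over $N$, write $N_{ij}=E_i\cdot NE_j$. By \eqref{wave},
$$\dot E_1=-\nu E_2-N_{13}E_3,\quad \dot E_2=\nu E_1-\eta E_3,\quad \dot E_3=N_{13}E_1+\eta E_2 .$$
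Differentiating $\sigma$ and $\eta$, we obtain
\begin{equation}\label{eta}
\dot\sigma=(N_{33}-\gamma)\sigma,\qquad \dot\eta+2N_{33}\eta=\nu N_{13}+E_3\cdot(\dot N+N^2)E_2 .
\end{equation}
From now on $E_i,\sigma,\nu,\eta,\gamma$ refer to $(k_0,a_0)$. Then $M=N+\sigma E_2\otimes E_1$ and
\begin{equation}\label{hess}
\dot M+M^2=\dot N+N^2+2\nu\sigma E_1\otimes E_1-\gamma\sigma E_2\otimes E_1 .
\end{equation}
Also $F_M=F_N\big(I+\int_0^tF_N^{-1}a_0\,ds\otimes k_0(0)\big)$, so $|F_M^{\pm1}|\le S^C$.

After a reflection we may assume that $\eta>0$ and $\dot\eta\le-1/h$ on $[T-1/h,T)$. Let $t_a$ be the time in this interval at which
$$\eta(t_a)=\eta_0:=S^{-1/10}.$$
Then $T-t_a\approx\eta_0$. Let $(k,a)$ be a wave over $M$ without damping such that $k(t_a)=E_3(t_a)$, and put $k_*=k(0)$. Let $k_i,a_i$ be the components in the frame $E_i$, and let $\rho^2=k_2^2+k_3^2$. Since $\frac d{dt}(k\times k_0)=N(k\times k_0)$, (T1) gives $\rho\approx1$ on $[0,T]$. The frame equations give
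\begin{equation}\label{keq}
\dot k_1=-N_{11}k_1-\sigma k_2+O(\rho),\qquad \dot k_2=-N_{22}k_2-2\eta k_3,\qquad \dot k_3=O(\rho).
\end{equation}

We describe the amplitude by $y=k_3a_2-k_2a_3$ and $z=-|k|^2a_1$, so that
\begin{equation}\label{rec}
a_2=\rho^{-2}(k_3y-k_1k_2a_1),\qquad a_3=-\rho^{-2}(k_2y+k_1k_3a_1).
\end{equation}
The vector $n=k\times a$ satisfies $\dot n=Mn+(\omega\cdot k)a$, where $\omega=\sigma E_3+O(1)$ is the vorticity of $M$. Hence $\frac d{dt}(k_0\cdot n)=(\omega\cdot k)\,k_0\cdot a$. This is an equation for $y=-n_1$. Next, with $k'=k-k_1E_1$,
$$|k|^2\dot a_1=(2k_1^2-|k|^2)N_{11}a_1-2\rho^2(\nu a_2+N_{13}a_3)+2k_1k'\cdot Na+2\sigma k_1k_2a_1,$$
while $\frac d{dt}|k|^2=-2\sigma k_1k_2+O(|k|^2)$. The terms with $\sigma$ cancel in $\dot z$. Using \eqref{rec}, we arrive at the linear system
\begin{equation}\label{yz}
\begin{gathered}
\dot y=O(1)y+\mathsf p z,\qquad \dot z=\mathsf q y+O(1)z,\\
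\mathsf p=\frac{\sigma k_3+O(|k|)}{|k|^2},\qquad \mathsf q=2\nu k_3-2\eta\frac{k_1k_3^2}{\rho^2}+O(|k||k_2|).
\end{gathered}
\end{equation}

\subsection*{Step 2. Growth}
In Steps 2 and 3 time is measured from $t_a$. Put
$$\nu_0=\nu(0)\approx1,\qquad t_1=\eta_0^{-1}\sqrt{\nu_0/S},\qquad t_-=-t_1,\qquad t_f=S^{-0.29},$$
and $\xi=S\eta_0t^2$, $\av\xi=\sqrt{1+\xi^2}$. On $[t_-,t_f]$ we have $|t|\le\eta_0^2$. Thus $\sigma/S$, $\nu/\nu_0$ and $\eta/\eta_0$ all equal $1+O(\eta_0)$. By \eqref{keq},
$$k_1=\xi+O(\eta_0\av\xi),\qquad k_2=-2\eta_0t\,(1+O(\eta_0)),\qquad k_3=1+O(\eta_0).$$
With $\mathsf p_0=S\av\xi^{-2}$ and $\mathsf e=\eta_0(1+\eta_0\xi)$, it follows that
$$\mathsf p=\mathsf p_0(1+O(\eta_0)),\qquad \mathsf q=2\nu_0-2\eta_0\xi+O(\mathsf e).$$

The ratio $r=z/y$ solves $\dot r=\mathsf q-\mathsf pr^2+O(1)r$. Define
$$r_1=\sqrt{2\nu_0/S}\,\av\xi,\qquad r_2=\eta_0t\xi,\qquad r_0=r_1-r_2,\qquad \bar r=r_1+|r_2| .$$
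Then $\bar r\lesssim\eta_0^2\av\xi\lesssim\mathsf e$ and $\mathsf p_0\bar r^2\lesssim1+\eta_0\xi$. A direct computation gives
$$\dot r_0+\mathsf p_0r_0^2=2\nu_0-2\eta_0\xi-\eta_0\xi\av\xi^{-2}.$$
So $d=r-r_0$ satisfies $\dot d=-2\mathsf p_0r_0d-\mathsf p_0d^2+O(\mathsf e)$ as long as $|d|\le\bar r$. We claim that
\begin{equation}\label{barrier}
\dot{\bar r}+2\mathsf p_0r_0\bar r\gtrsim1+\eta_0\xi .
\end{equation}
For $t\ge0$ the left side is at least $3\eta_0\xi+2\mathsf p_0(r_1^2-r_2^2)\ge4\nu_0+\eta_0\xi$. For $t\le0$ we have $\bar r=r_0\ge r_1$ and $\eta_0\xi\le\nu_0$, so it is at least $2\nu_0-\eta_0$. This proves \eqref{barrier}.

Choose the solution with $y(t_-)>0$ and $d(t_-)=0$. By \eqref{barrier}, the functions $\pm h^C\eta_0\bar r$ are barriers for $d$ when $C$ is large. Therefore $y>0$ and
\begin{equation}\label{ric}
r=r_1-r_2+O(\eta_0\bar r)\qquad\text{on }[t_-,t_f].
\end{equation}
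In particular,
$$\frac{\dot y}y=(1+O(\eta_0))\frac{\sqrt{2\nu_0S}}{\av\xi}-(1+O(\eta_0))\frac{\xi^2}{t\av\xi^2}+O(1).$$
Hence $y(t)\ge y(s)/S$ for $s\le t$. Moreover, $\log y$ increases by $\gtrsim\eta_0^{-1/2}=S^{1/20}$ between $t=0$ and $t=(S\eta_0)^{-1/2}$.

Normalize $\max y=1$ and put $a_*=a(t_-)$. Let $g(t)=\max_{[t_-,t]}y$, extended as a constant before $t_-$. By \eqref{rec} and \eqref{ric},
\begin{equation}\label{pol}
a_1/y=-r/|k|^2=O(\eta_0^2),\qquad a_2/y=1+O(\eta_0),\qquad a_3/y=O(\eta_0^2).
\end{equation}
Thus $g$ and $a_*$ have the stated bounds, and $y\le g\le Sy$. If $(\hat y,\hat z)$ is any other solution of \eqref{yz}, the Wronskian $\mathcal W=y\hat z-z\hat y$ is constant up to a factor $2$, and $\frac d{dt}(\hat y/y)=\mathsf p\mathcal W/y^2$. So the propagator $\Phi$ of the amplitude equation obeys
\begin{equation}\label{prop}
\|\Phi(t,s)\|\le S^Cy(t)/y(s),\qquad t_-\le s\le t\le t_f .
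\end{equation}

\subsection*{Step 3. The new coupling crosses zero}
Let $E_i^+,\sigma_+,\nu_+,\eta_+$ refer to $(k,a)$, and let $t\ge0$. By \eqref{rec} and \eqref{ric},
\begin{equation}\label{nvec}
n_1/y=-1,\qquad n_2/y=-(r_1+r_2)(1+O(\eta_0)),\qquad n_3/y=\xi+O(\eta_0\av\xi).
\end{equation}
Together with \eqref{pol}, this gives
$$y^{-2}\,n\cdot Ma=\mathsf p_0(r_1^2-r_2^2)-\nu_0+\eta_0\xi+O(\mathsf e)=\nu_0+O(\mathsf e).$$
Put $\kappa=S^{-1/50}$ and $t_2=t_1/\kappa$. Since $\eta_+=n\cdot Ma/(|k||a|^2)$, we get
\begin{equation}\label{early}
\eta_+=\nu_0\av\xi^{-1}(1+O(\kappa))\qquad\text{on }[0,t_2].
\end{equation}

On $[t_2,t_f]$ we use \eqref{eta} instead. There $r_1\lesssim\kappa r_2$ and $1/\xi\lesssim\eta_0$, so $E_i^+=E_i+O(\eta_0)$. Let $c_{ij}=E_i^+\cdot E_j$. Up to factors $1+O(\kappa)$, the formulas for $k$, $a$ and $n$ give
$$\sigma c_{12}=-\frac2t,\qquad \sigma c_{21}=\frac1t,\qquad c_{31}=-\frac1\xi,\qquad c_{32}=-\eta_0t .$$
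Consequently $\nu_+=\nu+O(\eta_0)$ and, by \eqref{hess},
\begin{align*}
E_3^+\cdot ME_3^+&=\frac{1+O(\kappa)}t,\qquad
E_1^+\cdot ME_3^+=N_{13}+O(\eta_0)+\frac{2+O(\kappa)}{\xi t},\\
E_3^+\cdot(\dot M+M^2)E_2^+&=E_3\cdot(\dot N+N^2)E_2+O(\eta_0)-\frac{2\nu+O(\kappa)}{\xi t}.
\end{align*}
Apply \eqref{eta} to both waves. The terms $2\nu/(\xi t)$ cancel, and we find
\begin{equation}\label{late}
\dot\eta_++\frac{2+O(\kappa)}t\,\eta_+=\dot\eta+O(\kappa)\Big(1+\frac1{\xi t}\Big).
\end{equation}
This equation has an integrating factor $w(t)=t^2(1+O(\kappa\log S))$. In view of \eqref{early},
$$w(t)\eta_+(t)=\frac{\nu_0+O(\kappa\log S)}{S\eta_0}-\int_{t_2}^tw(s)\big(|\dot\eta(s)|+O(\kappa)\big)\,ds .$$
Since $|\dot\eta|\approx1$, the function $\eta_+$ has a first positive zero $t_+\approx(S\eta_0)^{-1/3}=S^{-0.3}$. Subtracting the values of the last formula at $t$ and $t_+$ shows that $\eta_+\gtrsim t_+$ on $[t_2,t_+/2]$. For $t\ge t_+/2$ we have $1/(\xi t)\lesssim1$. So \eqref{early} and \eqref{late} yield
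\begin{equation}\label{cross}
\eta_+\ge\frac1S\ \text{ on }\Big[0,\frac{t_+}2\Big],\qquad
\dot\eta_+\le-\frac1{2h},\ \ \nu_+\ge\frac1{2h}\ \text{ on }\Big[\frac{t_+}2,t_++\frac1S\Big].
\end{equation}

\subsection*{Step 4. The past}
We return to the original time variable. We claim that $[0,t_-]$ is the union of $\lesssim\log^2S$ intervals on each of which the propagator, in either time direction, has norm at most $S^C$.

Wherever $\sigma\ge1$ in $[0,t_-]$, we have
\begin{equation}\label{past}
|\eta|\approx\min(1,T-t),\qquad |k||\eta|\gtrsim1 .
\end{equation}
The first relation follows from (T3), and it implies the second unless $t_a-t\le h^{-C}$. In that range $\eta\ge\eta_0$ and $k_3\ge1/2$, and \eqref{keq} gives $k_1\gtrsim S\eta_0(t_a-t)^2\gtrsim1/\eta_0$.

Divide $[0,t_-]$ into $\lesssim\log S$ intervals of length at most $h^{-C}$. We require that on each of them $\sigma$ and $T-t$ vary by at most a factor $2$, and that one of $|k_2|,|k_3|$ stays above $\rho/2$. If $\sigma\le2$ on such an interval, then $M=O(1)$ and there is nothing to prove. Otherwise $\sigma\ge1$ on it. By \eqref{keq}, either $|k_2|\gtrsim1$, or $k_2\exp\int N_{22}$ is monotone with speed $\approx|\eta|$. We split the interval at the zero of $k_2$, if there is one. Then $\int_I|k_2|\gtrsim|\eta||I|^2$ for every subinterval $I$.

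Also by \eqref{keq}, $k_1\exp\int N_{11}$ differs by $O(1)$ from a monotone function with speed $\approx\sigma|k_2|$. Split according to the dyadic size of this function. We obtain $\lesssim\log S$ subintervals $I$, on each of which $|k|\approx K_I$ for a constant $K_I\ge1$ and
$$\sigma|\eta||I|^2\lesssim\sigma\int_I|k_2|\lesssim K_I .$$
By \eqref{yz} and \eqref{past},
$$\int_I|\mathsf p|\int_I|\mathsf q|\lesssim|I|\Big(\frac\sigma{K_I^2}+\frac1{K_I}\Big)K_I\Big(|\eta||I|+\int_I|k_2|\Big)\lesssim1 .$$
After a further division into $\lesssim1$ pieces, this product is at most $1$. Gr\"onwall's inequality then bounds the propagator by $C$ in the norm $|y|+w_I|z|$, where $w_I=\int_I|\mathsf p|+(1+\int_I|\mathsf q|)^{-1}$. This norm is equivalent to $|a|$ up to a factor $S^C$. The claim follows.

\subsection*{Step 5. Perturbation}
Damping multiplies the amplitude by a scalar and changes neither the frame nor the couplings. This scalar varies by at most $e^{4h}$ on $[0,t_f]$ and by at most $2$ on $[t_-,t_f]$. We may therefore ignore it.

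By Duhamel's formula, $|F_{\wt M}-F_M|+|\wt k-k|\le S^{C-C_1}$. The projection on $k^\perp$ of any amplitude over $\wt M$ thus solves the amplitude equation over $M$, up to a linear term of norm $S^{C-C_1}$. For large $C_1$, Duhamel's formula shows that \eqref{prop} and the claim of Step 4 remain true for $\wt M$, and that $|\wt a-a|\le S^{C-C_1}y$ on $[t_-,t_f]$. On $[0,t_-]$ the propagator is at most $\exp(h^C\log^3S)$ in both directions. This proves (i).

Under the hypothesis of (ii), formula \eqref{eta} shows that $\nu_+$, $\eta_+$ and $\dot\eta_+$ change by at most $S^{C-C_1}$ on $[t_a,t_f]$. By \eqref{cross}, the perturbed $\eta_+$ has a first zero $T_+$ after $t_a$, close to $t_a+t_+$. Choose $c$ so that $c|\wt k||\wt a|=S_+$ at $T_+$. Then $c\le S^CS_+$. By (i), $c|\wt k||\wt a|<1$ on $[0,t_a]$, and it is at most $S^CS_+$ afterwards. Now \eqref{cross} gives (T1)--(T3) with $h_+$ in place of $h$. \qed

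\section{Estimates for the linearized system}\label{sec-lin}

An \emph{approximate solution} on $[0,T]$ is a pair $U=(u,b)\in C^1([0,T];H^\infty)$ of divergence-free fields that satisfies \eqref{mhd} with a residual $R=(R_1,R_2)\in C([0,T];H^\infty)$ added to the right sides. Let $X(t,\alpha)$ be the flow of $u$, and put $F=\na_\alpha X$, $M=\na u$ and $B=e_3+b$. We regard all functions as functions of $(t,\alpha)$. Then $D_t=\p_t+u\cdot\na$ is the time derivative at fixed label, and $\na=F^{-T}\na_\alpha$ is always the physical gradient. The linearized system, written $\mathcal L(v,\beta)=f$, is
\begin{equation}\label{lin}
\begin{cases}
D_tv+Mv-B\cdot\na\beta-\beta\cdot\na B+\na q=f_1,\\
D_t\beta-M\beta-B\cdot\na v+v\cdot\na B-\Delta\beta=f_2,\\
\na\cdot v=\na\cdot\beta=0,\qquad (v,\beta)|_{t=0}=0,
\end{cases}
\end{equation}
where $\na\cdot f_2=0$. For $f\in C([0,T];H^\infty)$ it has a unique solution in $C^1([0,T];H^\infty)$.

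We estimate this solution twice. A crude estimate controls all derivatives with an exponentially large constant. A fine estimate controls only the $L^2$ norm, with a good constant. Interpolation then gives good bounds for all derivatives.

Let $A\ge2$. A function of $\alpha\in\R^3$, or of $(\alpha,\theta)\in\R^3\times\mathbb T$, has \emph{size $A$} if its derivatives of each order $n$ have norm at most $A^{n+1}n!^2$, uniformly in $t$. The norm is that of $L^2\cap L^\infty$ for velocities, magnetic perturbations, residuals and their derivatives. It is that of $L^\infty$ for coefficients such as $F$, $B$, cutoffs and vector fields on the label space.

\begin{lemma}\label{gev}
Products and derivatives of functions of size $A$ have size $A^C$, and so do reciprocals of those bounded below by $1/A$. Let $f$ have size $A$.
\begin{itemize}
\item[(a)] If $Y_1,\dots,Y_n$ are vector fields of size $A$, then $\|Y_1\cdots Y_nf\|\le A^{C(n+1)}n!^2$.
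\item[(b)] If $\Phi$ preserves volume and its Jacobian matrix has size $A$, then $f\circ\Phi$ has size $A^C$.
\item[(c)] Let $V$ be divergence-free, let $V/\delta$ have size $A$, and let $\delta TA^C\le1$. Then the flow $\Phi$ of $V$ on $[0,T]$ is such that $(\Phi-\mathrm{id})/(\delta T)$ has size $A^C$.
\end{itemize}
\end{lemma}

\begin{proof}
These are standard Gevrey estimates. The norm $[f]_r=\sum_j\frac{r^{|j|}}{j!\,|j|!}\|\p^jf\|$ is submultiplicative, and $[\p f]_{r'}\le Cr(r-r')^{-2}[f]_r$. This gives the first assertions. It also gives (a), if the radius is reduced by $r/(2n)$ for each field. By Fa\`a di Bruno's formula and the inequality $(n_1+\dots+n_l)!\ge l!\,n_1!\cdots n_l!$ for $n_i\ge1$, we have $[f\circ\Phi]_{r'}\le[f]_r$ whenever the terms with $j\neq0$ in each $[\Phi_i]_{r'}$ sum to at most $r$. This gives (b), and it gives (c) by Picard iteration with $r'=r/2$.
\end{proof}

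To record smoothness along wave fronts we use transported vector fields, as in \cite{Chemin}. Let $1\le\lambda\le e^A$. Let $Z_1,Z_2,Z_3$ be time-independent divergence-free fields of size $A$ on the label space, and let $Z_{3+i}=\lambda^{-1}\p_{\alpha_i}$. For functions of $(\alpha,\theta)$ we add $Z_7=\p_\theta$. We write $\ZZ$ for a word in these letters and $|\ZZ|$ for its length. A function has \emph{$Z$-size $A$} if $\|\ZZ f\|\le A^{|\ZZ|+1}|\ZZ|!^2$ for all words. It then has size $A\lambda$. The approximate solution $U$ is \emph{$(A,\lambda)$-regular} if $T\le A$ and
$$F,\quad U,\quad \na U,\quad D_tU,\quad R\qquad\text{have $Z$-size }A .$$

We also use the Hilbert norms
$$\|f\|_\rho^2=\sum_{\ZZ}\frac{\rho^{2|\ZZ|}}{|\ZZ|!^4}\|\ZZ f\|_{L^2}^2 .$$
For $\rho'<\rho\le A^{-C}$, the Leibniz rule and Sobolev's inequality give
\begin{equation}\label{alg}
\|\na f\|_{\rho'}+\|\p_\theta f\|_{\rho'}\le\Big(\frac\lambda{\rho-\rho'}\Big)^C\|f\|_\rho,\qquad
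\|f_1f_2\|_{\rho'}\le\Big(\frac\lambda{\rho-\rho'}\Big)^C\|f_1\|_\rho\|f_2\|_\rho .
\end{equation}
Multiplication by a coefficient of $Z$-size $A$ has norm at most $A^C$. The terms in which the coefficient is differentiated contribute at most $\rho A^C$.

\begin{lemma}\label{crude}
Let $U$ be $(A,\lambda)$-regular and $\rho\le A^{-C}$. The Leray projection satisfies $\|\PP w\|_\rho\le2\|w\|_\rho$, and the solution of \eqref{lin} satisfies
$$\sup_t\|(v,\beta)\|_\rho\le\exp(A^C)\sup_t\|f\|_\rho .$$
\end{lemma}

\begin{proof}
In physical space a letter $Z$ is the divergence-free field $FZ$. Its gradient
\begin{equation}\label{lip}
\na(FZ)=(ZF+F\na_\alpha Z)F^{-1}
\end{equation}
has $Z$-size $A^C$. So the Lie derivatives along $FZ$ of vector fields and of one-forms have the form $Z+c$, where the matrix $c$ has $Z$-size $A^C$. Let $\ZZ^\sharp$ and $\ZZ^\flat$ be the corresponding iterated Lie derivatives. Then
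$$\ZZ\,\na\cdot w=\na\cdot\ZZ^\sharp w,\qquad \na\ZZ q=\ZZ^\flat\na q .$$
By the Leibniz rule, $\ZZ^\sharp w-\ZZ w$ is the sum, over nonempty subwords $\mathbf Y$, of $\mathbf Y^\sharp I$ times the complementary word applied to $w$. The same rule gives $|\mathbf Y^\sharp I|\le A^{C|\mathbf Y|}|\mathbf Y|!^2$ by induction, and the same holds for $\flat$. Hence replacing $\ZZ$ by $\ZZ^\sharp$ or $\ZZ^\flat$ changes the sequence that defines $\|w\|_\rho$ by at most $\frac1{10}\|w\|_\rho$.

Since $\ZZ^\sharp\PP w$ is orthogonal to $\ZZ^\flat(I-\PP)w$, the bound for $\PP$ follows. In the same way,
$$|(\na\cdot w,q)_\rho+(w,\na q)_\rho|\le\tfrac14\|w\|_\rho\|\na q\|_\rho .$$
Now write \eqref{lin} as
\begin{align*}
D_tv&=Mv+\PP(-2Mv+B\cdot\na\beta+\beta\cdot\na B+f_1),\\
D_t\beta&=\na\cdot(\na\beta+v\otimes B)+M\beta-v\cdot\na B+f_2 .
\end{align*}
The energy estimate gives
$$\frac d{dt}\|(v,\beta)\|_\rho^2+\|\na\beta\|_\rho^2\le A^C\|(v,\beta)\|_\rho^2+\|f\|_\rho^2 .$$
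All commutators involve only shorter words, so the computation is justified by truncating the sums. Gr\"onwall's inequality finishes the proof.
\end{proof}

We call $f$ \emph{$D$-tempered} if $\sup_t\|f\|_{1/D}\le e^D$.

\begin{lemma}\label{interp}
Let $f$ be $D$-tempered with $D\ge2$. Suppose that $\|f(t)\|_{L^2}\le x$, where $x\ge e^{-D}$. Then $\|Z_if(t)\|_{L^2}\le CD^3x$, and $f(t)/x$ has size $(\lambda D)^C$.
\end{lemma}

\begin{proof}
We may assume that $D$ is an integer. Each letter is skew-symmetric, so $\|Z_i^nf\|_{L^2}$ is log-convex in $n$. As $\|Z_i^Df\|_{L^2}\le(eD^3)^D$, we get $\|Z_i^nf\|_{L^2}\le(e^2D^3)^nx$ for $n\le D$. For $n\ge D$ we use $e^D\le e^{2n}x$ in the hypothesis. Plancherel's theorem handles mixed derivatives, and Sobolev's inequality gives the $L^\infty$ bounds.
\end{proof}

Let $K\subset\{|\alpha|\le A\}$ be compact. A \emph{phase near $K$} is a function $\phi(\alpha)$, defined within distance $1/2$ of $K$, such that $\na_\alpha\phi$ has size $A$ and $|\na_\alpha\phi|\ge1/A$. It may be multivalued as long as its gradient is single-valued. A regular approximate solution is \emph{$h$-layered}, with $h\ge1$, if the following hold for some $K$ and $\phi$.
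\begin{itemize}
\item[(L1)] $Z_i=\na_\alpha(\chi\alpha_i)\times\na_\alpha\phi$ for $i\le3$, where $\chi$ is a cutoff supported in the domain of $\phi$ and equal to $1$ within distance $1/4$ of $K$.
\item[(L2)] $U=U^-+W$ with both parts divergence-free, $|\na U^-|\le h$ and $|\na^2U^-|\le A$.
\item[(L3)] $W$ is supported on labels within distance $1/8$ of $K$, and $|W|+|Z_iW|\le A/\lambda$ for $i\le3$.
\end{itemize}
The next lemma is the key estimate. Its exponent involves only $h$, although $\na W$ may be far larger.

\begin{lemma}\label{thin}
Let $U$ be $(A,\lambda)$-regular and $h$-layered. Let $D\ge A$ and $\lambda\ge D^C$. If $f$ is $D$-tempered and $\sup_t\|f\|_{L^2}\le1$, then the solution of \eqref{lin} satisfies
$$\sup_t\|(v,\beta)\|_{L^2}\le\lambda e^{ChT}.$$
\end{lemma}

\begin{proof}
The Els\"asser variables $z^\pm=v\pm\beta$ satisfy
$$\p_tz^\pm+(u\mp B)\cdot\na z^\pm+z^\mp\cdot\na(u\pm B)+\na q=\pm\Delta\beta+f_1\pm f_2 .$$
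Let $z=(z^+,z^-)$ and $\varphi=(1-\lambda^{-1}\Delta)^{-1}z$. We use the two norms
$$N_0=\|z\|_{L^2},\qquad N_1^2=(z,\varphi)=\|\varphi\|_{L^2}^2+\lambda^{-1}\|\na\varphi\|_{L^2}^2 .$$
The magnetic diffusion has a favorable sign for both. By Lemmas \ref{crude} and \ref{interp},
\begin{equation}\label{tan}
\|Z_iz\|_{L^2}\le D^C(N_0+1).
\end{equation}
For every test function $w$ we also have
\begin{equation}\label{dual}
|(z,w)|\le N_1\big(\|w\|_{L^2}+\lambda^{-1/2}\|\na w\|_{L^2}\big).
\end{equation}

We first test the equation with $\varphi$. The terms with $W$ are divergences of products of $W$ and $z$, so they contribute at most $CA\lambda^{-1/2}N_0N_1$. In the remaining transport term we substitute $z=\varphi-\lambda^{-1}\Delta\varphi$ and integrate by parts, which gives at most $ChN_1^2$. By \eqref{dual}, the remaining stretching term is at most $C(h+A\lambda^{-1/2})N_1^2$. Thus
\begin{equation}\label{N1}
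\dot N_1\le ChN_1+CA\lambda^{-1/2}N_0+C .
\end{equation}

Next we test with $z$. Within label distance $1/4$ of $K$, the fields $FZ_1,FZ_2,FZ_3$ span, with bounds $A^C$, the plane orthogonal to $\mathbf n=\na\phi/|\na\phi|$. By \eqref{lip}, $|\na\mathbf n|\le A^C$ there. Let $\chi_1(\alpha)$ be a cutoff supported in this region and equal to $1$ on the support of $W$, and put $\zeta^\pm=\chi_1\mathbf n\cdot z^\pm$. By (L3),
$$|z\cdot\na W|\le A^C(|\zeta|+\lambda^{-1}|z|).$$
Because $\na\cdot z^\pm=0$, the normal derivative of $\zeta$ can be expressed through $z$ and its tangential derivatives. So \eqref{tan} controls the full gradient:
$$\|\na\zeta\|_{L^2}\le D^C(N_0+1).$$
Taking $w^\pm=\chi_1\zeta^\pm\mathbf n$ in \eqref{dual} gives $\|\zeta\|_{L^2}\le A^CN_1+\lambda^{-1/2}\|\na\zeta\|_{L^2}$. Therefore
\begin{equation}\label{N0}
\dot N_0\le ChN_0+A^CN_1+D^C\lambda^{-1/2}(N_0+1)+C .
\end{equation}

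By \eqref{N1} and \eqref{N0}, the quantity $\mathcal N=N_0+\lambda^{1/4}N_1$ satisfies
$$\dot{\mathcal N}\le(Ch+D^C\lambda^{-1/4})\mathcal N+C\lambda^{1/4}.$$
The lemma follows.
\end{proof}

\section{Adding a wave}\label{sec-add}

Let $U$ be $(A,\lambda)$-regular with $|b|\le1$. Let $\phi$ be a phase near a compact set $K$, not necessarily related to the letters $Z_i$. Suppose that $\phi(\alpha_*)=0$ at a point $\alpha_*\in K$. Put
$$k=\na\phi,\qquad \gamma=(B\cdot k)^2/|k|^2 .$$
At each label, $k$ solves the first equation of \eqref{wave} with $N=M$. Let $\Lambda\ge A\lambda$, and let $g:[0,T]\to[e^{-A},1]$ be nondecreasing.

\begin{proposition}\label{add}
There is an absolute constant $C_2$ with the following property. Put $A_+=\Lambda^{C_2}$. Let $A_+^4\le\mu\le e^A$, let $e^{i\mu\phi}$ be single-valued, and let $\sup_t\|R\|_{L^2}\le\mu^{-2}$. Assume the following.
\begin{itemize}
\item[(W1)] At each label in $K$, the propagator of the amplitude equation from $s$ to $t\ge s$ has norm at most $\Lambda g(t)/g(s)$.
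\item[(W2)] The field $a(t,\alpha)\perp k$ solves the amplitude equation, is supported in $K$, satisfies $|a|\le\Lambda g$, and has $Z$-size $A$ at one time.
\item[(W3)] If $f$ is $A^{C_2}$-tempered and $\sup_t\|f\|_{L^2}\le1$, then the solution of \eqref{lin} has $L^2$ norm at most $\Lambda$.
\end{itemize}
Then there is an approximate solution $U_+$ on $[0,T]$ with these properties.
\begin{itemize}
\item[(a)] It is $(A_+,\mu)$-regular and $(1+\sup|\na U|)$-layered with $K$ and $\phi$. Its residual has $L^2$ norm at most $e^{-A}$.
\item[(b)] We have $|U_+-U|\le\mu^{-1/2}$, $\ |\na U_+|\le\sup|\na U|+\sup|k||a|+1$, and
$$\|(U_+-U)(t)\|_{H^m}\le C_mA_+^{m+1}\big(\mu^{-2}+\mu^mg(t)\big)\qquad(m\ge0).$$
At $t=0$ the term $\mu^{-2}$ can be omitted, and the difference is supported in $K$.
\item[(c)] The matrices $\na u_+(t,X_+(t,\alpha_*))$ and $(M+a\otimes k)(t,\alpha_*)$ differ by at most $\mu^{-1/2}$ in $C^1([0,T])$.
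\end{itemize}
If $U$, $R$, $k$ and $a$ are axisymmetric, then {\rm(W3)} is needed only for axisymmetric $f$.
\end{proposition}

\begin{proof}
\emph{The expansion.} Put $\delta=1/\mu$ and $J=\lceil A\rceil+3$. We use profiles $f(t,\alpha,\theta)$, to be evaluated at $\theta=\mu\phi$. On profiles the physical gradient is $\wt\na=\na+\mu k\p_\theta$. Let $\av f$ be the mean in $\theta$, and let $f'=f-\av f$. For a profile $w\perp k$ of mean zero, put
$$\mathcal Kw=-\na\times\big(|k|^{-2}k\times\p_\theta^{-1}w\big).$$
Then $w+\delta\mathcal Kw$ is a curl with respect to $\wt\na$. We look for $U_+=U+(v,\beta)$, with pressure increment $q$, in the form
\begin{align*}
v&=\sum_{p=1}^J\delta^p(a_p+\delta\mathcal Ka_p+\bar v_p),& q&=\sum_{p=1}^J\delta^p(\delta\pi_p+\bar q_p),\\
\beta&=\wt\na\times G+\sum_{p=1}^J\delta^p\bar\beta_p,& G&=\sum_{p=1}^J\delta^{p+2}G_p .
\end{align*}
The oscillatory unknowns $a_p\perp k$, $\pi_p$ and $G_p$ have mean zero and are supported in $K$. The mean unknowns $\bar v_p,\bar\beta_p$ are divergence-free. Thus $v$ and $\beta$ are exactly divergence-free. The residual of $U_+$ would vanish if
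\begin{align}
\mathcal L(\av v,\av\beta)&=-R+\big(\na\cdot\av{\beta\otimes\beta-v\otimes v},\ \na\times\av{v\times\beta}\big),\label{e1}\\
(D_t+M^T-\wt\na\cdot\wt\na)G&=v'\times B+(v\times\beta)',\label{e2}\\
(D_t+M)v'+\wt\na q'&=B\cdot\wt\na\beta'+\beta'\cdot\na B+\wt\na\cdot(\beta\otimes\beta-v\otimes v)'.\label{e3}
\end{align}
Indeed, the curl of \eqref{e2} is the oscillatory part of the induction equation.

We start from $a_1=a\sin\theta$ and $\bar v_1=\bar\beta_1=0$. Then $\beta$ and $k\cdot v$ begin at order $\delta^2$. Write
$$G_p=G_p^0+G_p^1,\qquad G_p^0=-|k|^{-2}\p_\theta^{-2}a_p\times B .$$
In collecting powers of $\delta$, we count $R=\delta^2(\mu^2R)$ at order $2$. We count $\delta^{p+2}D_tG_p^0$ at order $p+2$, but $\delta^{p+2}D_tG_p^1$ at order $p$. The last convention avoids higher time derivatives. Note that $(B\cdot k)\,k\times\p_\theta^2G_p^0=-\gamma a_p$. At order $p$, equations \eqref{e1}--\eqref{e3} become
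\begin{align}
\mathcal L(\bar v_p,\bar\beta_p)&=f_p,\label{r1}\\
(\delta^2D_t-|k|^2\p_\theta^2)G_p^1&=\Sigma_p,\label{r2}\\
(D_t+M+\gamma)a_p+k\p_\theta\pi_p&=(B\cdot k)\,k\times\p_\theta^2G_p^1-(k\cdot\bar v_p)\p_\theta a_1+\Xi_p .\label{r3}
\end{align}
Apart from the term $-\mu^2R$ in $f_2$, the sources $f_p,\Sigma_p,\Xi_p$ are sums of at most $Cp$ terms with the following structure.
\begin{itemize}
\item Each term is linear or bilinear in $a_i,D_ta_i,\pi_i,G_i,\bar v_i,\bar\beta_i$ with $i<p$. In a bilinear term the two indices add up to at most $p+1$.
\item Each term involves a bounded number of operators $\na$ and $\p_\theta^{\pm1}$, and coefficients of $Z$-size $A^C$.
\item Each term of $\Sigma_p$ and $\Xi_p$ contains an oscillatory factor.
\end{itemize}

For $p=1$ the sources vanish, $G_1^1=0$, and \eqref{r3} is the amplitude equation. For $p\ge2$ we solve \eqref{r1}, \eqref{r2} and \eqref{r3} in this order, with zero initial data. If $\Xi$ denotes the right side of \eqref{r3}, the constraint $k\cdot a_p=0$ gives $|k|^2\p_\theta\pi_p=k\cdot(\Xi-2Ma_p)$. So \eqref{r3} is the amplitude equation with the projection of $\Xi$ on $k^\perp$ as source. The construction preserves the support $K$ of the oscillatory unknowns, and it preserves axisymmetry.

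\emph{Bounds.} We use the following observation twice. If $\Gamma\ge1$, $1\le x_1\le\Gamma$ and
\begin{equation}\label{recur}
1\le x_p\le\Gamma\max\{x_ix_l:\ i,l<p,\ i+l\le p+1\}\qquad(p\ge2),
\end{equation}
then $x_p\le\Gamma^{6p-9}$ for $p\ge2$, by induction.

First let $x_p\ge1$ bound the unknowns of order $p$, together with $D_ta_p$ and $D_t(\bar v_p,\bar\beta_p)$, in the norm $\|\cdot\|_{\rho_p}$, where $\rho_p=A^{-C}(1-\frac p{2J})$. For \eqref{r1} we use Lemma \ref{crude}. For \eqref{r3}, and for $a_1$, we use Gr\"onwall's inequality. For \eqref{r2}, the energy estimate
$$\delta^2\frac d{dt}\|G_p^1\|_\rho^2+A^{-C}\|\p_\theta G_p^1\|_\rho^2\le2\|\Sigma_p\|_\rho\|G_p^1\|_\rho$$
gives, uniformly in $\delta$,
\begin{equation}\label{stiff}
\|G_p^1(t)\|_\rho\le A^C\sup_{s\le t}\|\Sigma_p(s)\|_\rho,\qquad 0\le\rho\le A^{-C}.
\end{equation}
Time derivatives are read off from the equations. Since $\lambda,\mu\le e^A$, the bounds \eqref{alg} show that we may choose $x_p$ to satisfy \eqref{recur} with $\Gamma=\exp(A^C)$. Hence all unknowns and sources are $A^C$-tempered. We take $C_2$ larger than this exponent.

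Next let $x_p\ge1$ bound the $L^2$ norms of the same quantities, with the oscillatory ones divided by $g$. By Lemma \ref{interp}, each of them has size $\Lambda^C$ after division by $x_p$ or $x_pg$, respectively. So each derivative and each product costs only $\Lambda^C$. We apply (W3) to \eqref{r1}, \eqref{stiff} with $\rho=0$ to \eqref{r2}, and (W1) to \eqref{r3}. This gives \eqref{recur} with $\Gamma=\Lambda^C$. For large $C_2$ we have $\delta\Gamma^6\le\mu^{-1/2}$. Summing the series, we see that
\begin{equation}\label{sizes}
\begin{gathered}
\mu v'/g,\quad \mu^2\beta'/g,\quad \mu^2\av v,\quad \mu^2\av\beta,\quad \mu^2(v-\delta a_1),\\
\mu^2D_t(v-\delta a_1),\quad D_ta_1,\quad D_t\beta\qquad\text{have size }\Lambda^C .
\end{gathered}
\end{equation}
For $D_t\beta$ we used that the factor $\mu^2$ in $D_tG_p^1$ is absorbed by $\delta^{p+1}$. The new residual $R_+$ consists of the terms of order greater than $J$ in \eqref{e1} and \eqref{e3}, and of the curl of those in \eqref{e2}. So $\mu^{1+A/2}R_+$ has size $\Lambda^C$. This proves (b) and the bound for the residual.

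\emph{The new labels.} Let $\chi$ be a cutoff of size $C$ as in (L1). On $\R^3\times\mathbb T$ consider the vector field
$$V=\big(F^{-1}v,\ \mu\chi\,k\cdot v\big).$$
It is divergence-free. Since $k\cdot a_1=0$, \eqref{sizes} shows that $\mu V$ has size $\Lambda^C$. By Lemma \ref{gev}, its flow $\Phi=(\Phi_1,\Phi_2)$ is such that $\mu(\Phi-\mathrm{id})$ and $\mu\p_t\Phi$ have size $\Lambda^C$.

Near $K$ this flow preserves the graph $\theta=\mu\phi(\alpha)$. At distance more than $1/8$ from $K$, $\Phi_1$ does not depend on $\theta$. Therefore
$$X_+(t,\alpha)=X\big(t,\Phi_1(t,\alpha,\mu\phi(\alpha))\big).$$
A function with profile $f$ in the old labels has profile $f\circ\Phi$ in the new ones. In particular $U_+$, $\na U_+$, $(\p_t+u_+\cdot\na)U_+$ and $R_+$ have profiles of size $\Lambda^C$ in the new labels. So does
$$F_+=(F\circ\Phi_1)\big(\na_\alpha\Phi_1+\mu\p_\theta\Phi_1\otimes\na_\alpha\phi\big).$$

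Define the new letters by (L1) and by $\mu^{-1}\p_{\alpha_i}$. The first three annihilate $\phi$, so they act on profiles only through $\alpha$. The last three act as $\mu^{-1}\p_{\alpha_i}+\chi\p_{\alpha_i}\phi\,\p_\theta$. Lemma \ref{gev}(a) now shows that $U_+$ is $(A_+,\mu)$-regular. Conditions (L2) and (L3) hold with $W=(v',\beta')$. This proves (a).

Finally, by \eqref{sizes}, the profile of $\na u_+$ in the old labels is $M+a\otimes k\cos\theta+\delta\mathcal E$. Here $M$, $a\otimes k$, $\mathcal E$ and their time derivatives have size $\Lambda^C$. The curve $\Phi(t,\alpha_*,0)$ is within $\Lambda^C\delta$ of $(\alpha_*,0)$ in $C^1$. This proves (c).
\end{proof}

\section{The first wave}\label{sec-first}

Let $C_3\ge4$ be an absolute constant, to be fixed in Section \ref{sec-thm}. Given $h$, define $S,h_+,S_+$ as in Proposition \ref{ode}. An approximate solution $U$ on $[0,T]$ is a \emph{stage of level $h$} if the following hold.
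\begin{itemize}
\item[(S1)] $U$ is $(A,\lambda)$-regular and $h$-layered, with $A\ge S_+$ and $A^{C_3}\le\lambda\le e^h$.
\item[(S2)] $|b|\le1-1/\lambda$, $\ |\na U|\le S^2$ and $\sup_t\|R\|_{L^2}\le e^{-S}$.
\item[(S3)] At a label $\alpha_*\in K$ with $\phi(\alpha_*)=0$, the matrix $\na u$ is within $\lambda^{-1/2}$ of $N+a_0\otimes k_0$ in $C^1([0,T])$, where $(k_0,a_0)$ is an $h$-tuned wave over some $N$ on $[0,T]$.
\end{itemize}

\begin{proposition}\label{first}
For every sufficiently small $\ve>0$ there is a stage $U_1$ of level $h\ge1/\ve$ such that $U_1(0)$ is a Schwartz function, $|U_1|\le C\ve$, and $\|U_1(0)\|_{H^m}\le C_m\ve$ for all $m$.
\end{proposition}

\begin{proof}
We use cylindrical coordinates $(r,\vartheta,z)$ about the $x_3$-axis and write $x_h=(x_1,x_2)$. Put
$$L=\ve^{-6},\qquad s_0=|\log\ve|,\qquad T_0=2s_0\ve^{-7}.$$
An integer $n\ge1$, independent of $\ve$, will be fixed at the end. In this proof $O(\ve^p)$ means a bound $C_ns_0^C\ve^p$. Multiplicative constants may depend on $n$, but the exponents in bounds of the form $\ve^{-C}$ do not.

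\emph{Step 1. A slender vortex.} Choose a real even function $\psi$ with $\hat\psi\in C_c^\infty(\R)$, $\psi(0)=1$ and $\psi''(0)=-1$. Choose Schwartz fields $V(r)e_\vartheta$ and $\Psi(r)e_\vartheta$ on $\R^2$, with spectrum in $1\le|\xi_h|\le2$, such that
$$V(1)=V'(1)=1,\quad V''(1)=0,\qquad \Psi(1)=\tfrac12,\quad H(1)=0,\quad H'(1)=1,$$
where $H=(r\Psi)'/r$. This is possible by superposing Bessel functions $J_1(\tau r)$, because $J_1(\tau)$, $\tau J_1'(\tau)$ and $\tau^2J_1''(\tau)$ are linearly independent. Set
$$u^0=\ve^4\Big\{\psi(z/L)Ve_\vartheta+\na\times\big(\psi(z/L)\Psi e_\vartheta\big)\Big\}.$$
Then $\|u^0\|_{H^m}\le C_m\ve^4L^{1/2}=C_m\ve$.

Consider axisymmetric divergence-free fields with spectrum in $|\xi_h|\le C_n$, $|\xi_3|\le C_n/L$, and let $\|w\|_*=L^{-1/2}\|w\|_{L^2}$. By Bernstein's inequality, this norm controls each $\na_h^i(L\p_z)^jw$ in $L^\infty$ and in $L^\infty_zL^2_h$. We claim that
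\begin{equation}\label{bil}
\|\PP(w\cdot\na\hat w)\|_*\le CL^{-1}\|w\|_*\|\hat w\|_* .
\end{equation}
For all axisymmetric divergence-free fields,
\begin{gather}
w\cdot\na\hat w=w_r\p_r\hat w+w_z\p_z\hat w+\frac{w_\vartheta}r(\hat w_re_\vartheta-\hat w_\vartheta e_r),\label{cyl}\\
w_r=-\frac1r\int_0^r\p_zw_z\,r'dr',\qquad \|w_r\|_{L^\infty_h}\le C\|\p_zw_z\|_{L^2_h}.\label{rad}
\end{gather}
Since $|w_\vartheta|/r\le|\na_hw|$, this handles every term in \eqref{cyl} but the last. The last term equals $\na\Pi-\p_z\Pi\,e_z$ with $\Pi=\int_r^\infty w_\vartheta\hat w_\vartheta\,dr'/r'$. We have $|\Pi|\le C(1+r)^{-2}\|w\|_{H^1_h}\|\hat w\|_{H^1_h}$, and $\p_z\Pi$ obeys the same bound with $\p_z$ on one factor. This proves \eqref{bil}.

The linear semigroup of \eqref{mhd} is a contraction in $L^2$ and preserves spectra and axisymmetry. Let $U$ be the $n$-th Picard iterate for \eqref{mhd} on $[0,T_0]$, starting from the linear evolution of $(u^0,0)$. By \eqref{bil}, each iteration gains a factor $\ve^4T_0/L=O(\ve^3)$. So for small $\ve$,
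$$\|U\|_*\le C\ve^4,\qquad \sup_t\|R\|_{L^2}\le\ve^n .$$

We need the first two terms of $U$. Let $f$ have spectrum in $|\xi_h|\ge\tau$, and put $\beta_f=-\Delta^{-1}\p_zf$. The pair $(f,\beta_f)$ is a steady solution of the linear system up to the error $\p_z\beta_f$. So on $[0,T_0]$ the semigroup moves $(f,0)$ by at most
$$C\big((L\tau)^{-1}+T_0(L\tau)^{-2}\big)\|f\|_* .$$
Apply this to $u^0$ with $\tau=1$, and to $f^0=\PP(u^0\cdot\na u^0)$ with $\tau=\ve$. By the proof of \eqref{bil}, $f^0$ is the projection of $\ve^{14}$ times a bounded family of Schwartz functions of $(x_h,z/L)$. Its part with $|\xi_h|\le\ve$ is therefore $O(\ve^{15})$. We conclude that, in the norm $\|\cdot\|_*$,
\begin{equation}\label{exp}
u=u^0-tf^0+O(\ve^8),\qquad b=O(\ve^8),\qquad \p_tu=O(\ve^{14}).
\end{equation}

In the variables $(x_h,z/L)$, the meridional field $u_re_r+u_ze_z$ is $\ve^{10}$ times a field of size $C_n$. This follows from \eqref{rad} and the formula $u_re_r=-\na_h\Delta_h^{-1}\p_zu_z$. Since $\ve^{10}T_0\to0$, Lemma \ref{gev}(c) applies to its flow. The flow of $u$ is this flow followed by a rotation through the angle $\int u_\vartheta/r\,dt$. Hence $U$ is $(\ve^{-C},1)$-regular, with $Z_1=Z_2=Z_3=0$.

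\emph{Step 2. Axisymmetric stability.} We claim that for axisymmetric $f$ the solution of \eqref{lin} satisfies
\begin{equation}\label{axi}
\sup_{t\le T_0}\|(v,\beta)\|_{L^2}\le CT_0\sup_t\|f\|_{L^2}.
\end{equation}
We extract the Joule damping with a cross term, as is customary for such systems (cf. \cite{LWZ}). Let $\mathcal J=(1-\Delta)^{-1/2}$ and
$$E=\|(v,\beta)\|_{L^2}^2-\tfrac12(\mathcal J^2\p_zv,\beta),\qquad \mathcal D=\|\mathcal J\p_zv\|_{L^2}+\|\na\beta\|_{L^2}.$$
The constant-coefficient terms of \eqref{lin} contribute at most $-\frac18\mathcal D^2$ to $\dot E$. The other terms are divergences of products of $U$ with $(v,\beta)$. Their contribution through the cross term is thus at most $C\ve^4\mathcal DE^{1/2}$.

It remains to bound $(w\cdot\na Y,\hat w)$ for $w,\hat w\in\{v,\beta\}$ and $Y\in\{u,b\}$. By \eqref{cyl} and \eqref{rad}, the integrand is at most
$$C|\na Y|\big(|w_r||\hat w|+|w||\hat w_r|\big)+C\ve^{10}|w||\hat w| .$$
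Split $w$ at $|\xi|=1$. For the low frequencies we use \eqref{rad} and $\|\na Y\|_{L^\infty_zL^2_h}\le C\ve^4$. For the high frequencies we use $\|\na Y\|_{L^\infty}\le C\ve^4$ and $\|w_r\|_{L^2}\le\||\na|^{-1}\p_zw\|_{L^2}$, which holds for axisymmetric divergence-free fields. This gives $\||\na Y|w_r\|_{L^2}\le C\ve^4\mathcal D$, and likewise for $\hat w$. Young's inequality yields
$$\dot E\le C\ve^8E+C\|f\|_{L^2}E^{1/2}.$$
Since $\ve^8T_0\to0$, \eqref{axi} follows.

\emph{Step 3. A helical wave.} Put $z_0=-\ve^{-3}s_0$ and
$$K=\{(r-1)^2+(z-z_0)^2\le\ve^6\},\qquad \alpha_*=(1,0,z_0).$$
We use the time $s=\ve^7t-s_0$, and a prime now denotes $d/ds$. By \eqref{rad}, \eqref{exp} and $H(1)=0$, trajectories from $K$ have $r=1+O(\ve^3)$ and $z=z_0+O(1)$. The projection $\PP$ does not affect the azimuthal component of an axisymmetric field. So \eqref{exp} gives
$$\ve^{-4}u_\vartheta=\psi V+\ve^{10}t\,\psi\,(L\p_z\psi)\Big(\frac\Psi r\p_r(rV)-HV\Big)+O(\ve^4).$$
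This expansion may be differentiated with $\p_r$ and $L\p_z$. The large parenthesis equals $1$ at $r=1$. Along trajectories from $K$, in the cylindrical frame, we obtain
\begin{equation}\label{grad}
\begin{aligned}
\ve^{-4}\na u={}&\Omega\,(e_\vartheta\otimes e_r-e_r\otimes e_\vartheta)+\omega_0\,e_z\otimes e_r+e_\vartheta\otimes(\omega_1e_r+\omega_2e_z)\\
&+\mathrm{diag}\,(O(\ve^6))+O(\ve^{12})\,e_r\otimes e_z,
\end{aligned}
\end{equation}
where $\Omega=\ve^{-4}u_\vartheta/r$ and
$$\Omega,\ \omega_0=1+O(\ve^3),\qquad \omega_1=r\p_r\Omega=O(\ve^4),\qquad \omega_2=r\p_z\Omega=-\ve^9s+O(\ve^{10}).$$
By the last bound in \eqref{exp}, $\Omega',\omega_0',\omega_1'=O(\ve^3)$ and $\omega_2'=O(\ve^9)$. The error terms in \eqref{grad} keep their bounds after one differentiation in $s$.

Let $c_0=10^{-4}$ and $\mathsf Q(s)=s^2-1+c_0$. Take the phase
$$\phi=\vartheta+\tfrac12\ve^6\mathsf Q(-s_0)(z-z_0).$$
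Then $k_\vartheta=1/r$. By \eqref{wave} and \eqref{grad}, $k_r'=O(\ve)$ and $k_z'=\ve^6s+O(\ve^7)$. Hence
$$k_r=O(\ve),\qquad k_z=\tfrac12\ve^6\mathsf Q(s)+O(\ve^7),\qquad \gamma=O(\ve^{12}).$$
For an amplitude $a\perp k$ we have $a_\vartheta=-(k_ra_r+k_za_z)/k_\vartheta$. So, by \eqref{grad},
$$\ve^{-4}\,k\cdot Ma=\Omega\,\frac{k_r^2+k_\vartheta^2}{k_\vartheta}\,a_r+O(\ve^4)a_r+O(\ve^7)a_z .$$
Taking the rotation of the frame into account, we find from \eqref{wave} that
\begin{align*}
\ve^3a_r'&=2\Omega a_\vartheta+\frac{2k_r}{|k|^2}\,\ve^{-4}k\cdot Ma+O(\ve^6)a_r+O(\ve^{12})a_z\\
&=-2k_za_z+O(\ve^5)a_r+O(\ve^7)a_z,\\
\ve^3a_z'&=-(1+O(\ve^3))a_r+O(\ve^6)a_z .
\end{align*}
Thus $y=a_z$ and $y_1=-\ve^{-3}a_r$ solve Weber's system
\begin{equation}\label{weber}
y'=y_1,\qquad y_1'=\mathsf Qy,
\end{equation}
up to errors $O(\ve)$ in the coefficients.

Let $y_0=\exp\int\varrho\,ds$ be the solution of the exact system \eqref{weber} with $\varrho(-s_0)=s_0$. Then $d=\varrho+s$ satisfies $d'=c_0+2sd-d^2$ and $d(-s_0)=0$. So
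$$0\le d\le c_0e^{s^2}\int_{-\infty}^se^{-x^2}dx .$$
In particular, for $s\le2$ we have $d\le1/100$ and
$$w:=\tfrac12\mathsf Q-\varrho^2\le-\tfrac14 .$$
For $s\ge2$, as long as $w<0$ we have $\varrho<0$, and hence $d<s$ and $d'\ge c_0+sd$. These two inequalities cannot both persist. So $w$ has a first zero $s_1\in(2,C)$, and $\varrho(s_1)\le-1$. Moreover
\begin{equation}\label{trans}
w'=s-2\varrho\,(w+\tfrac12\mathsf Q)\ge2\qquad\text{whenever }s\ge2,\ \varrho<0,\ w\ge-1 .
\end{equation}

On $[-s_0,s_1+1]$ normalize $\max y_0=1$, and let $g$ be the running maximum of $y_0$. Then $g\le Cy_0$, and the initial value of $g$ lies between $e^{-s_0^2}$ and $e^{-s_0^2/2}$. The Wronskian argument that gave \eqref{prop} bounds the propagator of \eqref{weber} from $\hat s$ to $s\geq\hat s$ by $Cs_0^Cg(s)/g(\hat s)$. By Duhamel's formula the same bound holds for the true system. Its solution with the initial values of $(y_0,y_0')$ satisfies $y=y_0(1+O(\ve))$, and $y_1/y=\varrho+O(\ve)$ in $C^1$ with respect to $s$.

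We compute the couplings of this solution. In $\ve^{-4}(k\times a)\cdot Ma$, the rotation in \eqref{grad} contributes $\Omega k_z|a|^2$. The term with $\omega_0$ contributes $\omega_0a_r(k_ra_\vartheta-k_\vartheta a_r)$. After division by $y^2$, the other terms are $O(\ve^7)$ in $C^1$. Therefore
\begin{equation}\label{coup}
\eta=\ve^{10}\big(w+O(\ve)\big)\ \text{ in }C^1\text{ with respect to }s,\qquad \nu=\ve^7\big(-\varrho+O(\ve)\big).
\end{equation}

\emph{Step 4. Conclusion.} By \eqref{trans} and \eqref{coup}, the coupling $\eta$ at $\alpha_*$ has a first zero, at a time $T\le T_0$ that corresponds to $s=s_1+O(\ve)$. On a fixed $s$-interval around it, $|\dot\eta|\ge\ve^{17}$. Before that interval, $|\eta|\ge\ve^{10}/C$. Let $h=\ve^{-C}$ with $C$ large. Multiply the amplitude by a constant so that $|k||a|=S$ at $(T,\alpha_*)$. The wave at $\alpha_*$ is then $h$-tuned on $[0,T]$.

Multiply $a$ also by an axisymmetric cutoff of size $\ve^{-C}$, with values in $[0,1]$, supported in $K$ and equal to $1$ at $\alpha_*$. Then $|a|\le CSg$. We apply Proposition \ref{add} on $[0,T]$ with
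$$A=\Lambda=S_+,\qquad \lambda=1,\qquad \mu=\lceil A^{C_2C_3}\rceil .$$
Conditions (W1) and (W2) follow from Step 3, and (W3) from \eqref{axi}. The integer $\mu$ is bounded by a power of $1/\ve$ that does not depend on $n$. So we can fix $n$ with $\ve^n\le\mu^{-2}$.

Conclusions (a)--(c) show that $U_1=U_+$ is a stage of level $h$ and that $|U_1|\le C\ve$. The initial increment is supported in $K$, and its $H^m$ norm is at most $C_m\ve^{-C(m+1)}e^{-s_0^2/2}\le C_m'\ve$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-thm}

We first show that every stage has a successor.

\begin{lemma}\label{step}
Let $C_3$ be a sufficiently large absolute constant, and let $h$ be sufficiently large. Let $U$ be a stage of level $h$ on $[0,T]$. Then there are times $t_a$ and $T_+$ with
\begin{equation}\label{times}
T-S^{-1/11}<t_a<t_a+1/S<T_+<T,
\end{equation}
and a stage $U_+$ of level $h_+$ on $[0,T_+]$ with the same label $\alpha_*$, such that
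\begin{gather}
\|\na\times u(t_a)\|_{L^\infty}\ge S/3,\label{big}\\
\sup_{t\le T_+}\|U_+-U\|_{L^\infty}\le\frac1S,\qquad \sup_{t\le t_a}\|U_+-U\|_{H^m}\le\frac{C_m}S\quad(m\ge0).\label{small}
\end{gather}
Moreover, $U_+(0)-U(0)$ is supported in $|x-\alpha_*|\le1$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{ode} to the tuned wave in (S3). It provides $t_-,t_a,t_f,k_*,a_*$ and $g$. By \eqref{eta} we have $\sigma(t_a)\ge S/2$, and (S3) gives \eqref{big}.

Let $\phi$ be the phase of $U$. We place the new wave in the thin sheet
$$K_+=\{\alpha:\ |\alpha-\alpha_*|\le A^{-C_4},\ \ |\phi(\alpha)|\le A^{-C_4}/\lambda\}.$$
Near $\alpha_*$, the derivatives of $\na u$ along the level sets of $\phi$ are at most $A^C$, and the transverse derivative is at most $\lambda A^C$. For a large absolute constant $C_4$, (S1) and (S3) therefore give
$$|\na u-(N+a_0\otimes k_0)|\le1/h_+\qquad\text{at every label in }K_+ .$$
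At $\alpha_*$ the same bound holds for the time derivative. Thus part (i) of Proposition \ref{ode} applies at every label in $K_+$, with the phase
$$\phi_+(\alpha)=k_*\cdot(\alpha-\alpha_*)$$
and the corresponding Joule damping. Part (ii) applies at $\alpha_*$ and provides $T_+$ and $c$.

Let $\chi_0$ be a fixed Gevrey cutoff with values in $[0,1]$, supported in $[-1,1]$ and equal to $1$ near $0$. Put
$$\chi_+(\alpha)=\chi_0(A^{C_4}|\alpha-\alpha_*|)\,\chi_0(A^{C_4}\lambda\phi(\alpha)).$$
Since $Z_1,Z_2,Z_3$ annihilate $\phi$, Lemma \ref{gev}(a), applied in the variables $(\alpha,\lambda\phi)$, shows that $\chi_+$ has $Z$-size $A^C$. Let $a$ be the solution of the amplitude equation whose value at $t_-$ is $c\chi_+$ times the projection of $a_*$ on $(\na\phi_+)^\perp$. This value has $Z$-size $A^C$.

We apply Proposition \ref{add} on $[0,T_+]$ with $K_+$ and $\phi_+$, with a fixed power of $A$ in place of $A$, and with
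$$\Lambda=\exp(S^{1/50}),\qquad \mu=\exp(S^{1/30}).$$
The conditions on the parameters and on the residual follow from (S1) and (S2). Conditions (W1) and (W2) follow from Proposition \ref{ode}(i). Condition (W3) follows from Lemma \ref{thin}, because $\lambda\ge A^{C_3}$ and $\lambda e^{ChT}\le e^{Ch^2}\le\Lambda$. This requirement fixes $C_3$.

For large $h$, the new size $A_+=\exp(C_2S^{1/50})$ exceeds any fixed power of $S$, and $A_+^{C_3}\le\mu\le e^{h_+}$. Also $1+S^2\le h_+$. This gives (S1) at level $h_+$. We have $|b_+|\le1-1/\mu$ and $|\na U_+|\le S^2+h_+^2S_++1\le S_+^2$, and the residual is at most $e^{-A}\le e^{-S_+}$. This gives (S2). Condition (S3) follows from Proposition \ref{add}(c) and Proposition \ref{ode}(ii).

Finally, $\mu^{-1/2}\le1/S$, and for $t\le t_a$ Proposition \ref{add}(b) gives
$$\|U_+-U\|_{H^m}\le C_me^{C_2(m+1)S^{1/50}}\Big(e^{-2S^{1/30}}+e^{mS^{1/30}-S^{1/21}}\Big).$$
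This implies \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start from the stage $U_1$ of Proposition \ref{first} and apply Lemma \ref{step} repeatedly. We obtain stages $U_j$ of levels $h_j$ on intervals $[0,T_j]$. Put $S_j=h_j^Q$, and let $t_j$ be the time $t_a$ associated with $U_j$. We have $S_1\ge1/\ve$ and $S_{j+1}\ge S_j^{11}$. By \eqref{times}, the times $t_j$ increase strictly, the times $T_j$ decrease, and both converge to the same limit $T_*\le T_1<\infty$.

By \eqref{small}, the sequence $U_i$ converges in $C([0,t_j];H^l)$ for all $j$ and $l$. The residuals tend to zero in $L^2$. So the limit $U=(u,b)\in C([0,T_*);H^\infty)$ solves \eqref{mhd}. Solutions in $C_tH^3$ are unique by the usual $L^2$ estimate, so $U$ is the solution with the datum $U(0)$.

This datum is the sum of $U_1(0)$ and a smooth compactly supported function, so it is a Schwartz function. By Proposition \ref{first} and \eqref{small},
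$$\|U(0)\|_{H^m}+\sup_{t<T_*}\|U(t)\|_{L^\infty}\le C_m\Big(\ve+\sum_jS_j^{-1}\Big)\le C_m\ve .$$
We choose $\ve$ so small that this is at most $\epsilon_0/2$.

Finally, \eqref{big} and \eqref{small} with $m=3$ give
$$\|\na\times u(t_j)\|_{L^\infty}\ge\frac{S_j}3-C\sum_{i\ge j}S_i^{-1}\longrightarrow\infty .$$
Hence the solution cannot be continued beyond $T_*$, and Theorem \ref{main} is proved.
\end{proof}

\end{document}
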